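\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\def\supp{\mathop{\mathrm{supp}}\nolimits}
\def\Re{\mathop{\mathrm{Re}}\nolimits}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\T{{\mathcal{T}}}
\def\W{{\mathcal{W}}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}

\title[Solitons and finite energy radiation for the 3D cubic NLS]{The final state problem for the cubic nonlinear Schr\"odinger equation with solitons and finite energy radiation in three space dimensions}
\author{Claude}
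\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the final state problem for the focusing cubic nonlinear Schr\"odinger equation in three space dimensions. Given finitely many ground state solitons with distinct velocities and an arbitrary free wave in the energy space, we construct a solution that approaches their sum, up to a modulation of the positions and phases of the solitons. The free wave is subject to no smallness, decay or Fourier support condition, and the relative velocities may be small. The proof is an energy method that uses no dispersive estimate for the linearized equation. Its main point is that the waves emitted by two different solitons are asymptotically orthogonal.
\end{abstract}

\maketitle

\section{Introduction}
We study the large time behavior of solutions to the focusing cubic nonlinear Schr\"odinger equation (NLS) in three space dimensions:
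\begin{align}
\label{NLS}
i\partial_t u-H_0u=-F(u),\quad x\in\R^3,\quad t\in\R,
\end{align}
where $u$ is $\C$-valued, $H_0=-\frac12\Delta$ and $F(u)=|u|^2u$. The soliton resolution conjecture predicts that a generic global solution splits into finitely many solitons and a free wave (see \cite{Tao,HJW}). Our subject is the converse question: is every such configuration realized by a solution? This is the existence problem of scattering theory in the channels that contain solitons. We answer it affirmatively for ground states with distinct velocities and for every free wave in $H^1(\R^3)$.

Let us describe the asymptotic profile. Fix $n\ge1$, frequencies $\omega_1,\dots,\omega_n>0$ and pairwise distinct velocities $v_1,\dots,v_n\in\R^3$. Let $Q_j$ be the ground state, that is, the positive radial $H^1$-solution to
$$
H_0Q_j+\omega_jQ_j=Q_j^3.
$$
It is smooth and decays exponentially together with its derivatives. Given a path $x_j(t)\in\R^3$ and a phase $\theta_j(t)\in\R$, we put
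$$
\T_j(t)f(x)=e^{i\theta_j(t)+iv_j\cdot(x-x_j(t))}f(x-x_j(t)),\quad q_j(t)=\T_j(t)Q_j.
$$
The function $q_j$ solves \eqref{NLS} when $\dot x_j=v_j$ and $\dot\theta_j=\omega_j+|v_j|^2/2$. For a scattering datum $u_+$, the profile is
\begin{align}
\label{u_p}
u_{\mathrm p}(t)=\sum_{j=1}^nq_j(t)+e^{-itH_0}u_+.
\end{align}

\begin{theorem}
\label{theorem_1}
Let $\omega_j$ and $v_j$ be as above, and let $u_+\in H^1(\R^3)$ be arbitrary. Then there exist $T_0>0$, a solution $u\in C([T_0,\infty);H^1(\R^3))$ to \eqref{NLS} and $C^1$-functions $x_j,\theta_j$ such that, as $t\to\infty$,
$$
\|u(t)-u_{\mathrm p}(t)\|_{H^1(\R^3)}\to0,\quad \dot x_j(t)\to v_j,\quad \dot\theta_j(t)\to\omega_j+\frac{|v_j|^2}2.
$$
\end{theorem}

\begin{remark}
The datum $u_+$ may be large, need not belong to any weighted space, and may have Fourier transform concentrated near the $v_j$. No lower bound on $|v_j-v_k|$ is imposed. The assumption $u_+\in H^1$ is also necessary for the conclusion.
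\end{remark}

When $u_+=0$, such solutions are called multi-solitons. They were constructed by Merle \cite{Merle} and Martel--Merle \cite{MM} for mass-critical and subcritical powers, and by C\^ote--Martel--Merle \cite{CMM} for supercritical powers, including \eqref{NLS}. Much less is known when both solitons and radiation are prescribed. Fr\"ohlich--Tsai--Yau \cite{FTY} constructed a wave operator for one soliton and a small localized wave for the Hartree equation. Gustafson--Nakanishi--Tsai \cite{GNT} worked in the energy space, with one small soliton bound by a potential and small radiation. For generalized KdV equations, C\^ote \cite{Cote} allowed several solitons, with radiation in weighted Sobolev spaces.

For the Cauchy problem, scattering to one soliton of \eqref{NLS} was proved on a center-stable manifold by Schlag \cite{Schlag} and Beceanu \cite{Beceanu}. Several solitons of NLS were treated by Perelman \cite{Perelman} and Rodnianski--Schlag--Soffer \cite{RSS}, for small localized perturbations and large relative velocities. These four works rest on spectral conditions and dispersive estimates for the linearized operator. The recent large data wave operators of \cite{KM2,ShenWu} involve no solitons. To our knowledge, Theorem \ref{theorem_1} is the first result for NLS in which several solitons are combined with an arbitrary free wave of finite energy.

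Our starting point is the idea of Kawamoto--Mizutani \cite{KM}, who solved a final state problem with a long-range potential without global Strichartz estimates for the perturbed propagator. They control the remainder by a conserved energy norm, and use that the prescribed wave leaves the core of the potential. Bound states then do no harm. We apply this idea with the potentials created by the solitons: only the free propagator is estimated, and the linearized operators enter through their quadratic forms and unstable modes.

The new difficulty is that each soliton has its own conserved norm, attached to its rest frame. Gluing these norms by spatial cutoffs, as in \cite{MM,CMM}, gives an inequality of the type
$$
\|\ep(t)\|_{H^1}^2\le C\int_t^\infty\|\ep(s)\|_{H^1}^2\frac{ds}s+\text{errors},\quad \ep=u-u_{\mathrm p}.
$$
It is useful only if the errors decay like a sufficiently large power of $t$, whereas $u_+\in H^1$ provides no rate at all. The loss reflects the energy that a wave could gain by bouncing between moving solitons. We therefore use no spatial cutoff in the energy. Instead, we split $u$ according to the soliton that emitted each part, and prove that the exchange of mass and momentum between these parts is $O(t^{-\kappa})$ (Proposition \ref{proposition_interaction}).

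The exchange is a double Duhamel integral, which converges absolutely only in dimension five or higher; compare Tao \cite{Tao}. In dimension three we need two gains. At a distant point, the wave emitted by a soliton has its frequencies near a curve, so that Bernstein's inequality makes it small. Moreover, it arrives with nonzero relative velocity, and therefore interacts only with the part of $u$ that moves away from, or towards, the receiving soliton. That part obeys a Strichartz estimate.

Several tools are borrowed. The splitting into channels is familiar from charge transfer models \cite{Yajima}, and the incoming/outgoing decomposition goes back to Enss \cite{Enss}. Rough data are handled by duality and compactness as in Nakanishi \cite{Nakanishi}, and the unstable modes by the topological argument of \cite{CMM}.

\begin{remark}
We claim neither uniqueness nor a rate of convergence, and we do not prove that $x_j(t)-v_jt$ converges. Equal velocities and excited states are not covered.
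\end{remark}

\noindent
\textbf{Organization of the paper.} Section \ref{section_2} collects linear estimates. Theorem \ref{theorem_1} is proved in Section \ref{section_3}, except for two frequency localized estimates, which are established in Appendix \ref{appendix}.

\section{Preliminary materials}
\label{section_2}
We write $\|f\|_p=\|f\|_{L^p(\R^3)}$, $\|f\|=\|f\|_2$, $\<f,g\>=\int f\overline g\,dx$, $(f,g)=\Re\<f,g\>$, $D=-i\nabla$ and $U(t)=e^{-itH_0}$. Fix a radial $\varphi\in C_0^\infty(\R^3)$ with $0\le\varphi\le1$, $\varphi=1$ for $|x|\le1$ and $\varphi=0$ for $|x|\ge2$. Set $P_{\le M}=\varphi(D/M)$ and $P_{>M}=1-P_{\le M}$.

We use the dispersive estimate $\|U(t)f\|_p\lesssim|t|^{-3(1/2-1/p)}\|f\|_{p'}$ for $2\le p\le\infty$, the Strichartz estimate \cite{KT}
$$
\|w\|_{L^\infty L^2\cap L^2L^6}\lesssim\|w(t_1)\|+\|(\partial_t+iH_0)w\|_{L^1L^2+L^2L^{6/5}}
$$
on any interval containing $t_1$, and the local smoothing estimate \cite{KPV}
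\begin{align}
\label{smoothing}
\|U(t)P_{>M}f\|_{L^2(\R;L^2(|x-y|\le R))}\lesssim(R/M)^{1/2}\|f\|.
\end{align}

\begin{lemma}
\label{lemma_kernel}
{\rm(1)} If $\operatorname{dist}(x,\supp f)\ge R\ge1$, then $|U(\sigma)f(x)|\lesssim|\sigma|^{-1/2}R^{-1}\|f\|_{W^{1,1}}$.

{\rm(2)} $|U(\sigma)f(x)|\lesssim(1+|\sigma|+|x|)^{-3/2}$, uniformly for $f$ in a bounded subset of $\mathcal S(\R^3)$.

{\rm(3)} Let $|\partial^\alpha a(p)|\lesssim_\alpha\rho^{-|\alpha|}$, where $\rho$ is a positive constant or $\rho=\<p\>$. Then the convolution kernel $k_\sigma$ of $a(D)U(-\sigma)$ satisfies, for every $\ell\ge4$,
$$
|k_\sigma(y)|\lesssim_\ell\int_{\supp a}\Big(\frac1{\rho|y+\sigma p|}+\frac{|\sigma|}{|y+\sigma p|^2}\Big)^\ell dp.
$$
If $\rho$ is constant and $|\sigma|\rho^2\ge1$, then also $|k_\sigma(y)|\lesssim|\sigma|^{-3/2}$.
\end{lemma}

\begin{proof}
For (1), integrate by parts once in $\int e^{i|x-y|^2/(2\sigma)}f(y)dy$. Part (2) follows from the dispersive estimate and $xU(\sigma)=U(\sigma)(x+\sigma D)$. For (3), integrate by parts $\ell$ times in $\int e^{i(y\cdot p+\sigma|p|^2/2)}a(p)dp$. For the last bound, first cut out smoothly the ball of radius $|\sigma|^{-1/2}$ around $-y/\sigma$.
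\end{proof}

The linearization at $Q_j$ is the real-linear operator
$$
L_j\eta=(H_0+\omega_j-3Q_j^2)\Re\eta+i(H_0+\omega_j-Q_j^2)\Im\eta.
$$
It is symmetric for $(\cdot,\cdot)$ and annihilates $iQ_j$ and $\nabla Q_j$. The next lemma, taken from \cite{DR} and \cite{CMM} after rescaling, is the only spectral information we need.

\begin{lemma}
\label{lemma_coercive}
There exist $\alpha_j>0$ and nonzero $Y_j^\pm\in\mathcal S(\R^3)$ with $-iL_jY_j^\pm=\pm\alpha_jY_j^\pm$, such that, for some $c,C>0$ and all $\eta\in H^1$,
$$
(L_j\eta,\eta)\ge c\|\eta\|_{H^1}^2-C\big\{(\eta,iQ_j)^2+|(\eta,\nabla Q_j)|^2+(\eta,iY_j^+)^2+(\eta,iY_j^-)^2\big\}.
$$
\end{lemma}

Since $iY_j^\pm=\pm\alpha_j^{-1}L_jY_j^\pm$, these two functions are orthogonal to $iQ_j$ and $\nabla Q_j$. In particular, the six test functions in the lemma are linearly independent over $\R$.

\section{The proof of Theorem \ref{theorem_1}}
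\label{section_3}
We solve \eqref{NLS} backward from a large time $T$ and prove estimates that are uniform in $T$.

\subsection{Integral equations}
Put $r(t)=U(t)u_+$ and $c_0=\frac1{10}\min(\{1\}\cup\{|v_j-v_k|\}_{j\ne k})$. By density, $\|r(t)\|_3+\|r(t)\|_4\to0$ as $t\to\infty$. Three constants will be fixed in this order: a small absolute constant $\kappa>0$, a small $\delta\in(0,c_0/100)$, and a large $T_*$. Until the final step of the proof we make the following assumption.

\begin{assumption}
\label{assumption_A}
$T_*\le t_0\le T$, $u\in C([t_0,T];H^1)$ solves \eqref{NLS}, and $x_j,\theta_j\in C^1([t_0,T])$. Moreover, $\ep=u-u_{\mathrm p}$ satisfies:
\begin{itemize}
\item $\|\ep(t)\|_{H^1}$, $|\dot x_j(t)-v_j|$ and $t^{-1}|x_j(t)-v_jt|$ are at most $\delta$ on $[t_0,T]$;
\item $\ep(T)=\sum_j\T_j(T)\zeta_j$, where the $\zeta_j$ lie in a fixed bounded subset of $\mathcal S(\R^3)$.
\end{itemize}
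\end{assumption}

Implicit constants never depend on $t_0,T,u,x_j,\theta_j$. The symbol $o(1)$ denotes a quantity bounded by $\nu(t)$, where $\nu$ is a function decreasing to $0$ that is also independent of $t_0,T,u,x_j,\theta_j$. Time intervals are always contained in $[t_0,T]$.

Let $d_j(t,x)=|x-x_j(t)|$ and $d=\min_jd_j$. If $T_*$ is large, then
\begin{align}
\label{basic}
\|u\|_{H^1}+\|F(u)\|_{W^{1,1}}\lesssim1,\quad \|u\|_{L^3\cap L^4(d>R)}\lesssim e^{-cR}+\delta,
\end{align}
with constants independent of $\delta$. We introduce the cutoffs
$$
\chi_j=\varphi\Big(\frac{x-x_j(t)}{t^{4/5}}\Big),\quad \chi_0=1-\sum_{j=1}^n\chi_j,\quad \psi_j=\varphi\Big(\frac{x-v_jt}{c_0t}\Big).
$$
Note that $\psi_j=1$ on $\supp\chi_j$ and that $d_j\ge c_0t/2$ on $\supp(1-\psi_j)$. On $\supp\psi_j$ we have $d=d_j$ and $d_k\ge c_0t$ for $k\ne j$.

Set $F_j=\chi_jF(u)$ for $0\le j\le n$, and $\phi_0=r(T)$, $\phi_j=\T_j(T)(Q_j+\zeta_j)$ for $j\ge1$. Then $u=u_0+u_1+\dots+u_n$, where
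\begin{align}
\label{integral_equation}
u_j(t)=U(t-T)\phi_j-i\int_t^TU(t-s)F_j(s)ds\in C([t_0,T];H^1).
\end{align}
From now on, $j$ and $k$ range over $1,\dots,n$. Lemma \ref{lemma_kernel} (2) gives
\begin{align}
\label{data}
|U(t-T)\phi_j(x)|\lesssim\<d_j(t,x)\>^{-3/2}.
\end{align}
Next, let $\chi(s,\cdot)$ be bounded in $W^{1,\infty}$ and vanish on the ball $B(x,cR)$ for $t\le s\le t+cR$, where $R\ge1$. Using Lemma \ref{lemma_kernel} (1) for these $s$, and the dispersive estimate for the others, we get
\begin{align}
\label{pointwise}
\Big|\int_t^TU(t-s)[\chi F(u)](s)ds\Big|(x)\lesssim R^{-1/2}.
\end{align}
In particular,
\begin{align}
\label{pointwise_u_j}
|u_j(t,x)|\lesssim t^{-1/2}\quad\text{if}\quad d_j(t,x)\ge c_0t/2.
\end{align}

\subsection{Estimates away from the solitons}

\begin{lemma}
\label{lemma_exterior}
There is a function $0\le B(t)\lesssim1$ with $\|B\|_{L^{8/3}(t,T)}=o(1)$ such that, for $R\ge1$,
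$$
\|u(t)\|_{L^4(d>R)}\lesssim B(t)+R^{-1/4}.
$$
Consequently, on $\{d>R\}$,
\begin{align}
\label{exterior}
\|u\|_3^2\lesssim B^{4/3}+R^{-1/3},\quad \|F(u)\|_1\lesssim B^2+R^{-1/2},\quad \|F(u)\|_{6/5}\lesssim B^{8/3}+R^{-2/3}.
\end{align}
\end{lemma}

\begin{proof}
Let $\beta(t,R)=\|u(t)\|_{L^4(d>R)}$. Take a Lipschitz function $\chi$ of $d/R$ that equals $1$ for $d\le R/2$ and $0$ for $d\ge3R/4$. Choose $c\in(0,1)$ so that the paths move by at most $R/8$ in time $cR$, and put
$$
y(t)=\int_t^{\min\{t+cR,T\}}U(t-s)[(1-\chi)F(u)](s)ds.
$$
By Duhamel's formula, \eqref{data} and \eqref{pointwise}, we have
$$
|u|\le\min\{|u|,CR^{-1/2}\}+|r|+|y|\quad\text{on}\quad\{d>R\}.
$$
The first term has $L^4$-norm $O(R^{-1/4})$ because $\|u\|\lesssim1$. Hence, with $C_1$ independent of $\delta$,
$$
\beta(t,R)\le C_1\Big(\|r(t)\|_4+R^{-1/4}+\int_t^{\min\{t+R,T\}}(s-t)^{-3/4}\beta(s,R/2)^3ds\Big).
$$
For a large constant $R_1$, define $B(t)=\sup_{R\ge R_1/2}(\beta(t,R)-2C_1R^{-1/4})_+$. By \eqref{basic}, the range $R_1/2\le R\le R_1$ does not contribute if $R_1$ is large and then $\delta$ is small. For $R\ge R_1$, insert $\beta(s,R/2)\le B(s)+2C_1(R/2)^{-1/4}$ in the integral. The second summand contributes $O(R^{-1/2})$, which is at most $C_1R^{-1/4}$ for large $R_1$. Thus
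$$
B(t)\lesssim\|r(t)\|_4+\int_t^T(s-t)^{-3/4}B(s)^3ds.
$$
By the Hardy--Littlewood--Sobolev inequality on $(t,T)$,
$$
\|B\|_{L^q}\lesssim\|r\|_{L^q(t,\infty;L^4)}+\|B\|_{L^8}^2\|B\|_{L^q},\quad q=8,\ 8/3.
$$
The first term is $o(1)$ since $r\in L^{8/3}L^4\cap L^\infty L^4$. A continuity argument in $t$ gives $\|B\|_{L^8}=o(1)$, and then $\|B\|_{L^{8/3}}=o(1)$. Finally, \eqref{exterior} follows by interpolation with $\|u\|\lesssim1$.
\end{proof}

\begin{lemma}
\label{lemma_far}
On the interval $[t,T]$,
\begin{align}
\label{far_1}
\|F_0\|_{L^2W^{1,6/5}}+\|u_0\|_{L^2W^{1,6}}+\|u_0-r\|_{L^\infty H^1}=o(1).
\end{align}
There are functions $0\le b_1,b_2\le|u|$ with $\|b_1\|_{L^2(t,T;L^6)}=o(1)$ and $\|b_2(t)\|_6^2\lesssim t^{-8/15}$ such that
\begin{align}
\label{far_2}
|F_0|+|\nabla F_0|\lesssim(b_1^2+b_2^2)(|u|+|\nabla u|).
\end{align}
Moreover, for every interval $I\subset[\tau,2\tau]$,
\begin{align}
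\label{emitted}
\Big\|\int_IU(-s)F_k(s)ds\Big\|\lesssim1.
\end{align}
\end{lemma}

\begin{proof}
Let $\chi$ be a Lipschitz cutoff equal to $1$ for $d\le t^{4/5}/4$ and to $0$ for $d\ge t^{4/5}/2$. By \eqref{exterior}, $\|(1-\chi)F(u)\|_{6/5}\lesssim B^{8/3}+t^{-8/15}$, which is $o(1)$ in $L^2(t,T)$. So
$$
u'=r-i\int_t^TU(t-s)[(1-\chi)F(u)](s)ds
$$
is $o(1)$ in $L^2(t,T;L^6)$. By \eqref{data} and \eqref{pointwise}, $|u-u'|\lesssim t^{-2/5}$ on $\supp\chi_0$. This proves \eqref{far_2} with $b_1=\min\{|u|,|u'|\}$ and $b_2=\min\{|u|,t^{-2/5}\}$. It follows that $\|F_0\|_{W^{1,6/5}}\lesssim\|b_1\|_6+t^{-8/15}$, and the Strichartz estimate yields \eqref{far_1}. Finally,
\begin{align}
\label{localized}
(\partial_t+iH_0)(\psi_ku)=iF_k+i\psi_kF_0+O_{L^2}(t^{-1}).
\end{align}
Applying $U(-t)$, integrating over $I$ and using \eqref{far_1}, we obtain \eqref{emitted}.
\end{proof}

The next two lemmas are proved in Appendix \ref{appendix}. The first says that high frequencies interact weakly with the solitons. The second is a Strichartz estimate for the part of $u$ that moves relative to the $j$-th soliton. For fixed $j$ we write $\Pi_\lambda=1-\varphi((D-v_j)/\lambda)$.

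\begin{lemma}
\label{lemma_high}
If $\tau\ge t_0$, $I\subset[\tau,\tau^3]$ and $M\ge\tau^\kappa/2$, then $\|P_{>M}F_j\|_{L^2(I;L^{6/5})}\lesssim M^{-1}$.
\end{lemma}

\begin{lemma}
\label{lemma_fast}
If $\tau\ge t_0$ and $I\subset[\tau,2\tau]$, then $\|\Pi_{c_0/8}(\psi_ju)\|_{L^2(I;L^6(d_j>\tau^\kappa))}\lesssim1$.
\end{lemma}

\subsection{Interaction estimates}

\begin{proposition}
\label{proposition_interaction}
Let $j\ne k$ and $|\partial^\alpha m(p)|\lesssim_\alpha\<p\>^{1-|\alpha|}$. Then
\begin{align}
\label{interaction_1}
\int_t^T\<F_j,m(D)u_k\>ds=O(t^{-\kappa}).
\end{align}
Moreover, for every $k$,
\begin{align}
\label{interaction_2}
\int_t^T\int_{d_k\ge c_0s/2}(|F_0|+|\nabla F_0|)|u_k|\,dxds=o(1).
\end{align}
\end{proposition}

\begin{proof}
We divide the range of integration into intervals $I=[\tau,\min\{2\tau,T\}]$ with dyadically growing $\tau$. Put $N=\tau^\kappa$ and $\tau'=\min\{\tau^3,T\}$. A term is called negligible if it is $O(\tau^{-\ell})$ for every $\ell$. The exponents $C$ in $N^C$ below are absolute and do not depend on $\kappa$. We fix $\kappa<1/100$ so that $N^{C+1}\le\tau^{1/30}$ for all of them.

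\smallskip
\textit{Step 1. Splitting of $u_k$.} For $t\in I$, write $u_k=u^{\mathrm{far}}+u^{\mathrm{hi}}+u^{\mathrm{lo}}$, where
$$
u^{\mathrm{hi}}=-iP_{>N}\int_t^{\tau'}U(t-s)F_k\,ds,\quad u^{\mathrm{lo}}=-iP_{\le N}\int_t^{\tau'}U(t-s)F_k\,ds.
$$
By \eqref{data} and the dispersive estimate, $|u^{\mathrm{far}}|\lesssim\tau^{-3/2}$ where $d_k\ge c_0t/2$. In the same way, $|\<F_j,m(D)u^{\mathrm{far}}\>|\lesssim\tau^{-3/2}$. Here we put half a derivative on each of $F_j$ and $F_k$, and use that multipliers of order $1/2$ map $W^{1,1}$ to $L^1$.

Lemma \ref{lemma_high} and the Strichartz estimate give $\|u^{\mathrm{hi}}\|_{L^2(I;L^6)}\lesssim1$. Decomposing into dyadic frequencies $M\ge N$, they also give
$$
\int_I|\<F_j,m(D)u^{\mathrm{hi}}\>|dt\lesssim\sum_{M\ge N}M\cdot M^{-1}\cdot M^{-1}\lesssim N^{-1}.
$$

Divide $I$ into $O(N^2)$ intervals $J$ of length at most $\tau N^{-2}$. For each $J$, let $t_1=\min\{\sup J+\tau N^{-2},\tau'\}$ and
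$$
g=-iP_{\le N}\int_{t_1}^{\tau'}U(-s)F_k(s)ds.
$$
By \eqref{emitted}, $\|g\|\lesssim\log\tau$. If $t\in J$ and $t\le s\le t_1$, then $(s-t)|p|\le4\tau/N$ for $|p|\le2N$. So by Lemma \ref{lemma_kernel} (3), the difference $u^{\mathrm{lo}}-U(t)g$ and its image under $m(D)$ are negligible in $L^6\cap L^\infty(d_k\ge c_0t/2)$. In particular,
\begin{align}
\label{u_k_Strichartz}
\|u^{\mathrm{hi}}+u^{\mathrm{lo}}\|_{L^2(I;L^6(d_k\ge c_0t/2))}\lesssim N^C.
\end{align}

\textit{Step 2. Proof of \eqref{interaction_2}.} We use \eqref{far_2}. By \eqref{pointwise_u_j}, the term with $b_1$ is bounded by
$$
\int_t^Ts^{-1/2}\|b_1\|_4^2ds\lesssim\int_t^Ts^{-1/2}\|b_1\|_6^{3/2}ds=o(1).
$$
By Step 1, the term with $b_2$ contributes $O(\tau^{-1/2}+\tau^{1/2-8/15}N^C)=O(\tau^{-\kappa})$ on $I$. This is summable over dyadic $\tau$.

\smallskip
\textit{Step 3. The emitted wave is small near the $j$-th soliton.} Let $t\in J$, $x\in\supp\chi_j(t)$, $s\ge t_1$ and $y\in\supp\chi_k(s)$, and put $\sigma=s-t$. We may assume $t_1<\tau'$, so that $\sigma\gtrsim sN^{-2}$. We have
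$$
x-y+\sigma p=s(v_j-v_k)+\sigma(p-v_j)+E,\quad |E|\le2\delta s+4s^{4/5}.
$$
The modulus is at least $c_0s$ when $|p-v_j|\le2c_0$. By Lemma \ref{lemma_kernel} (3), up to a negligible error we may therefore replace $m(D)U(t)g$ on $\supp\chi_j$ by the free wave
$$
h(t)=U(t)\Pi_{c_0}m(D)g.
$$
We claim that, for $h'\in\{h,\partial_1h,\partial_2h,\partial_3h\}$,
\begin{align}
\label{h_small}
\|h'\|_{L^\infty(J;L^\infty(\supp\chi_j))}+\|h'\|_{L^2(J;L^\infty(\supp\chi_j))}\lesssim N^C\tau^{-1/20}.
\end{align}

Fix $(t,x)$ as above and let $\rho=\tau^{-9/20}$. The curve
$$
p(s)=\frac{x_k(s)-x}{s-t},\quad t_1\le s\le\tau',
$$
satisfies $|p(s)|\lesssim N^2$ and $|p'(s)|\lesssim N^2/\sigma$. Its length is thus $O(N^2\log\tau)$. Choose $\Omega(p)$ equal to $1$ within distance $\rho$ of the curve, supported within distance $3\rho$, and with $|\partial^\alpha\Omega|\lesssim\rho^{-|\alpha|}$. The kernel of $\Omega(D)$ has $L^2$-norm $O(N^C\rho)$ and is negligible outside the ball of radius $\tau^{4/5}$. Hence, up to a negligible term,
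$$
|\Omega(D)h'(t,x)|\lesssim N^C\rho\,\|h'(t)\|_{L^2(d_j\le5\tau^{4/5})}.
$$

To estimate $(1-\Omega(D))h'(t,x)$, split the source $F_k(s)$ at $d_k=s^{1/2}$. Suppose $|y-x_k(s)|\le s^{1/2}$ and $p\in\supp(1-\Omega)$. Then
$$
|x-y+\sigma p|\ge\sigma\rho-s^{1/2}\ge\sigma\rho/2,\quad \sigma\rho^2\gtrsim\tau^{1/10}N^{-2}.
$$
By Lemma \ref{lemma_kernel} (3), the inner part of the source gives a negligible contribution. By the last bound in that lemma and \eqref{exterior}, the outer part gives at most
$$
N^C\int_{t_1}^{\tau'}s^{-3/2}\big(B(s)^2+s^{-1/4}\big)ds\lesssim N^C\tau^{-3/4}.
$$
We have shown that
\begin{align}
\label{Bernstein}
\|h'(t)\|_{L^\infty(\supp\chi_j)}\lesssim N^C\big(\rho\|h'(t)\|_{L^2(d_j\le5\tau^{4/5})}+\tau^{-3/4}\big).
\end{align}
Since $\|h'\|\lesssim N^C$, this proves the first bound in \eqref{h_small}.

For the second, let $\mathbf 1_t$ be the indicator function of $\{d_j(t,\cdot)\le5\tau^{4/5}\}$. The operator $\mathbf 1_tU(t-t')\Pi_{c_0}^2P_{\le N}^2\mathbf 1_{t'}$ is bounded on $L^2$. It is negligible when $|t-t'|$ exceeds a large multiple of $\tau^{4/5}$, by Lemma \ref{lemma_kernel} (3), because $|p-v_j|\ge c_0\ge100\delta$ on the support of its symbol. The $TT^*$ argument gives $\|\mathbf 1_th'\|_{L^2(J;L^2)}\lesssim N^C\tau^{2/5}$. As $\rho\tau^{2/5}=\tau^{-1/20}$, \eqref{Bernstein} now implies \eqref{h_small}.

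\smallskip
\textit{Step 4. Proof of \eqref{interaction_1}.} Let $w=\psi_ju$, which equals $u$ on $\supp\chi_j$. Write $w=w^{\mathrm f}+w^{\mathrm s}$ with $w^{\mathrm f}=\Pi_{c_0/8}w$. The Fourier transforms of $w^{\mathrm s}$ and $F(w^{\mathrm s})$ are supported in $|p-v_j|\le3c_0/4$, while that of $h$ is supported in $|p-v_j|\ge c_0$. Therefore the pairing of $w^{\mathrm s}$ or $F(w^{\mathrm s})$ with $\gamma h'$ is negligible whenever $\gamma$ is a smooth bump function at a scale between $N$ and $\tau$.

Let $\chi^\circ=\varphi((x-x_j(t))/N)$. Since $\|F(w)-F(w^{\mathrm s})\|_{L^1(d_j>N)}\lesssim\|w^{\mathrm f}\|_{L^6(d_j>N)}$, Lemma \ref{lemma_fast} and \eqref{h_small} give
$$
\Big|\int_J\<(\chi_j-\chi^\circ)F(u),h\>dt\Big|\lesssim N^C\tau^{-1/20}.
$$
In the remaining term we use $iF(u)=(\partial_t+iH_0)u$ and integrate by parts:
$$
i\int_J\<F(u),\chi^\circ h\>dt=\big[\<u,\chi^\circ h\>\big]_{\partial J}-\int_J\big\<w,(\partial_t\chi^\circ+iH_0\chi^\circ)h-i\nabla\chi^\circ\cdot\nabla h\big\>dt.
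$$
The boundary term is $O(N^C\tau^{-1/20})$ by \eqref{h_small}. The last integrand is supported in $N\le d_j\le2N$, and $w$ may be replaced in it by $w^{\mathrm f}$. By Lemma \ref{lemma_fast} and \eqref{h_small}, it obeys the same bound. Summing over $J$ and adding the terms of Step 1, we find that $I$ contributes $O(\tau^{-\kappa})$ to \eqref{interaction_1}. Summation over $\tau$ finishes the proof.
\end{proof}

\subsection{Energy estimates}
The conserved energy is $E(f)=\frac14\|\nabla f\|^2-\frac14\|f\|_4^4$. Put
$$
K_j=\omega_j+\frac{|v_j|^2}2-v_j\cdot D,\quad S_j(f)=E(f)+\frac12(K_jf,f).
$$
Then $\T_j^{-1}(H_0+K_j)\T_j=H_0+\omega_j$. Hence $q_j$ is a critical point of $S_j$ with Hessian $\T_jL_j\T_j^{-1}$, and $S_j(q_j)$ is a constant. Our modified energy is
$$
\W(t)=E(u-r)+\frac12\sum_{j=1}^n(K_ju_j,u_j).
$$

\begin{lemma}
\label{lemma_conservation}
For $j\ne k$ and $m$ as in Proposition \ref{proposition_interaction},
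\begin{align}
\label{orthogonality}
\<m(D)u_j,u_k\>=o(1),\quad \|u_j\|_{H^{1/2}}\lesssim1.
\end{align}
Moreover, $\W(t)=\W(T)+o(1)$.
\end{lemma}

\begin{proof}
At time $T$, the quantity $\<m(D)u_j,u_k\>$ is $O(T^{-1})$. Its derivative is a sum of two terms of the form treated in \eqref{interaction_1}. This proves the first assertion. The second follows by taking $m(p)=\<p\>$, because $\sum_ju_j=u-u_0$ is bounded in $H^1$.

Let $f\in\mathcal S(\R^3)$. By \eqref{integral_equation}, \eqref{basic} and the dispersive estimate, the pairings of $U(t)f$ with $u_j$ and with $u-r$ are $O_f(t^{-1/2})$. Approximating $u_+$ in $H^1$ by Schwartz functions and using \eqref{far_1} and \eqref{orthogonality}, we obtain
\begin{align}
\label{cross}
(\nabla(u-r),\nabla r)=o(1),\quad (K_ju_j,u_0)=o(1).
\end{align}
Since $\|r\|_4=o(1)$, it follows that $E(u-r)=E(u)-\frac14\|\nabla u_+\|^2+o(1)$. Thus $E(u-r)$ is constant up to $o(1)$.

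Next we use $u=u_0+\sum_ku_k$ and $F_j+\psi_jF_0=\psi_jF(u)$ to compute
\begin{align*}
\frac12\frac d{dt}\big\{(K_ju_j,u_j)+2(K_ju_j,u_0)\big\}
&=(iF_j,K_j(u_j+u_0))+(iF_0,K_ju_j)\\
&=(i\psi_jF(u),K_ju)-\sum_{k\ne j}(iF_j,K_ju_k)-(i\psi_jF_0,K_ju_0)\\
&\quad-\sum_{k\ne j}(i\psi_jF_0,K_ju_k)+(i(1-\psi_j)F_0,K_ju_j).
\end{align*}
Each term on the right has integral $o(1)$ over $[t,T]$. The first equals $-\frac14\int(v_j\cdot\nabla\psi_j)|u|^4dx$, which is $O(t^{-1}B^4+t^{-2})$ by Lemma \ref{lemma_exterior}. For the second we use \eqref{interaction_1}, and for the third \eqref{far_1}. In the last two we move $K_j$ to the left and use \eqref{interaction_2}. Together with \eqref{cross}, this completes the proof.
\end{proof}

Set $\eta_j=\T_j^{-1}\ep$ and $a_j^\pm=(\eta_j,iY_j^\mp)$.

\begin{proposition}
\label{proposition_energy}
Suppose in addition that
\begin{align}
\label{modulation}
(\eta_j,iQ_j)=0,\quad(\eta_j,\nabla Q_j)=0,\quad 1\le j\le n.
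\end{align}
Then
$$
\|\ep(t)\|_{H^1}^2\lesssim\sum_j\big(|a_j^+(t)|^2+|a_j^-(t)|^2+\|\zeta_j\|_{H^1}^2\big)+o(1).
$$
\end{proposition}

\begin{proof}
Write $u_j=q_j+\ep_j$. By \eqref{far_1}, $\ep=\sum_j\ep_j+o(1)$ in $H^1$. By \eqref{pointwise_u_j} and \eqref{orthogonality}, the $\ep_j$ are bounded in $H^{1/2}$ and satisfy
\begin{align}
\label{separation}
\|\<d_j\>^{-2}\ep_k\|=o(1),\quad \<m(D)\ep_j,\ep_k\>=o(1),\quad j\ne k.
\end{align}
We expand $\W$ around the solitons. Since $S_j'(q_j)=0$, the linear term is $\sum_j(K_jq_j,\ep_j-\ep)+o(1)=o(1)$. With $V_jf=2|q_j|^2f+q_j^2\overline f$, we obtain
\begin{align*}
\W(t)&=\sum_jS_j(q_j)+\frac12\mathcal H+O(\|\ep\|_{H^1}^3)+o(1),\\
\mathcal H&=\frac12\|\nabla\ep\|^2+\sum_j\big\{(K_j\ep_j,\ep_j)-(V_j\ep,\ep)\big\}.
\end{align*}

Let $\Lambda\ge1$ be a large constant, $P=P_{\le\Lambda}$ and $X=((1-P^2)\nabla\ep,\nabla\ep)\ge0$. By \eqref{separation},
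\begin{align*}
\|\nabla\ep\|^2&=\sum_j\|\nabla P\ep_j\|^2+X+o(1),\\
\sum_j((1-P^2)K_j\ep_j,\ep_j)&\ge-C\sum_j((1-P^2)\<D\>\ep_j,\ep_j)\ge-C\Lambda^{-1}X-o(1),\\
(V_j\ep,\ep)&=(V_jP\ep_j,P\ep_j)+O(\Lambda^{-1}\|\ep\|_{H^1}^2)+o(1).
\end{align*}
Hence, with $\eta_j'=\T_j^{-1}P\ep_j$,
$$
\mathcal H\ge\sum_j(L_j\eta_j',\eta_j')+\frac12X-C\Lambda^{-1}\|\ep\|_{H^1}^2-o(1).
$$
The pairings of $\eta_j'$ and of $\eta_j$ with the six test functions differ by $O(\Lambda^{-1}\|\ep\|_{H^1})+o(1)$. We also have $\|\ep\|_{H^1}^2\lesssim\sum_j\|\eta_j'\|_{H^1}^2+X+o(1)$, with a constant independent of $\Lambda$. For large $\Lambda$, Lemma \ref{lemma_coercive} and \eqref{modulation} therefore give
$$
\mathcal H\ge c\|\ep\|_{H^1}^2-C\sum_j(|a_j^+|^2+|a_j^-|^2)-o(1).
$$
The cubic term is absorbed if $\delta$ is small. On the other hand,
$$
\W(T)=\sum_jS_j(\phi_j)+o(1)=\sum_j\big\{S_j(q_j)+O(\|\zeta_j\|_{H^1}^2)\big\}+o(1).
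$$
The proposition now follows from Lemma \ref{lemma_conservation}.
\end{proof}

It remains to choose the data at time $T$ and to let $T\to\infty$.

\begin{proof}[Proof of Theorem \ref{theorem_1}]
\textit{Step 1. Modulation.} Suppose that $u(t)-r(t)$ is close in $H^1$ to a sum of well separated solitons. The implicit function theorem gives locally unique $C^1$-parameters $x_j,\theta_j$ for which \eqref{modulation} holds, and they depend continuously on $u$ (see \cite{CMM}). Put $\xi_j=\dot x_j-v_j$ and $\mu_j=\dot\theta_j-v_j\cdot\dot x_j+|v_j|^2/2-\omega_j$. Then \eqref{NLS} reads
$$
\partial_t\eta_j+iL_j\eta_j+(i\mu_j-\xi_j\cdot\nabla)(Q_j+\eta_j)=G_j,
$$
where $G_j$ collects the terms that are nonlinear in $\eta_j$ or contain $r$ or another soliton. If $\|\ep\|_{H^1}\le\delta$ and $|x_k-v_kt|\le\delta t$ for all $k$, then for each fixed $Z\in\mathcal S(\R^3)$,
$$
|(G_j,Z)|\lesssim\|\ep\|_{H^1}^2+o(1)\Big(1+\sum_k(|\xi_k|+|\mu_k|)\Big).
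$$
Pairing the equation first with $iQ_j$ and $\nabla Q_j$, and then with $iY_j^\mp$, we get
\begin{align}
\label{ODE}
|\xi_j|+|\mu_j|\lesssim\|\ep\|_{H^1}+o(1),\quad |\dot a_j^\pm\mp\alpha_ja_j^\pm|\lesssim\|\ep\|_{H^1}^2+o(1).
\end{align}

\textit{Step 2. Final data.} Let $\nu>0$ be a continuous function on $[0,\infty)$, decreasing to $0$, that dominates the terms $o(1)$ in \eqref{ODE} and in Proposition \ref{proposition_energy}. Put $\varrho(t)=t^{-1}\int_0^t\nu(s)^{1/2}ds$. Then
$$
\varrho\to0,\quad\varrho^2\ge\nu,\quad-\varrho/t\le\dot\varrho\le0.
$$
Let $\mathcal B=(\{|y|\le1\}\times[-1,1])^n\subset\R^{4n}$ and
$$
\Theta(t)=\Big(\frac{x_j(t)-v_jt}{t\varrho(t)^{1/2}},\ \frac{a_j^-(t)}{\varrho(t)}\Big)_{1\le j\le n}.
$$
Fix $T>T_0$, where $T_0\ge T_*$ is large. Given $\Theta_T\in\mathcal B$, we choose $u(T)$ as in Assumption \ref{assumption_A} so that
$$
\theta_j(T)=0,\quad a_j^+(T)=0,\quad \Theta(T)=\Theta_T,
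$$
and \eqref{modulation} holds at time $T$. To do so, take $\zeta_j$ in the real span of the six test functions of Lemma \ref{lemma_coercive}. Once $x_j(T)$ is fixed, the remaining conditions form a linear system whose matrix is a small perturbation of an invertible block diagonal Gram matrix. Its solution depends continuously on $\Theta_T$ and satisfies $\|\zeta_j\|_{H^1}\lesssim\varrho(T)$.

\smallskip
\textit{Step 3. Bootstrap.} Let $C_*$ be a large constant. Let $[t_*,T]\subset[T_0,T]$ be the largest interval on which the modulated solution satisfies
\begin{align}
\label{bootstrap}
\|\ep(t)\|_{H^1}\le C_*\varrho(t),\quad|a_j^+(t)|\le\varrho(t),\quad\Theta(t)\in\mathcal B.
\end{align}
As \eqref{NLS} is energy subcritical, the solution extends slightly beyond $t_*$. If $T_0$ is large, depending on $C_*$, then \eqref{ODE} shows that Assumption \ref{assumption_A} holds on $[t_*,T]$.

Proposition \ref{proposition_energy} gives $\|\ep\|_{H^1}\le C\varrho$ with $C$ independent of $C_*$, and we fix $C_*=2C$. Integrating the equation for $a_j^+$ backward from $T$ gives $|a_j^+|\lesssim C_*^2\varrho^2$. Thus the first two inequalities in \eqref{bootstrap} are strict for large $T_0$. If $t_*>T_0$, we must have $\Theta(t_*)\in\partial\mathcal B$.

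The exit from $\mathcal B$ is transversal. Indeed, by \eqref{ODE} and for large $T_0$,
\begin{align*}
\frac d{dt}|x_j-v_jt|&\le CC_*\varrho<\frac12\varrho^{1/2}\le\frac d{dt}(t\varrho^{1/2})&&\text{if }|x_j-v_jt|=t\varrho^{1/2},\\
\frac d{dt}|a_j^-|&\le-\alpha_j\varrho+CC_*^2\varrho^2<-\frac\varrho t\le\dot\varrho&&\text{if }|a_j^-|=\varrho.
\end{align*}
So $\Theta$ leaves $\mathcal B$, backward in time, as soon as it touches $\partial\mathcal B$. Suppose that $t_*>T_0$ for every $\Theta_T$. Then $t_*$ depends continuously on $\Theta_T$, and $t_*=T$ when $\Theta_T\in\partial\mathcal B$. The map $\Theta_T\mapsto\Theta(t_*)$ is then a retraction of $\mathcal B$ onto $\partial\mathcal B$, which contradicts Brouwer's theorem. Hence for some $\Theta_T$, \eqref{bootstrap} holds on all of $[T_0,T]$.

\smallskip
\textit{Step 4. Passage to the limit.} Take a sequence $T\to\infty$. The solutions of Step 3 are bounded in $H^1$ and their time derivatives are bounded in $H^{-1}$. The functions $x_j,\theta_j$ are uniformly Lipschitz, and we may assume $\theta_j(T_0)\in[0,2\pi]$. Along a subsequence, the parameters converge locally uniformly. The solutions converge weakly in $H^1$ at each time, and strongly in $L^3_{\mathrm{loc}}$, locally uniformly in time.

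The limit $u\in L^\infty([T_0,\infty);H^1)$ solves \eqref{NLS}. By uniqueness in this class \cite[Chapter 4]{Cazenave}, it belongs to $C([T_0,\infty);H^1)$. Weak lower semicontinuity gives
$$
\|u(t)-u_{\mathrm p}(t)\|_{H^1}\le C_*\varrho(t)\to0.
$$
The limiting parameters are Lipschitz and satisfy $|\xi_j|+|\mu_j|\lesssim\varrho$ almost everywhere. Finally, replace $x_j-v_jt$ and $\theta_j-(\omega_j+|v_j|^2/2)t$ by their averages over $[t,t+1]$. This makes the parameters $C^1$ and changes $u_{\mathrm p}$ by $O(\varrho)$ in $H^1$.
\end{proof}

\appendix
\section{The proofs of Lemmas \ref{lemma_high} and \ref{lemma_fast}}
\label{appendix}
All space-time norms below are taken over $I$.

\begin{proof}[Proof of Lemma \ref{lemma_high}]
For a large constant $R_0$, let
$$
A(M)=\|P_{>M}u\|_{L^2L^6},\quad A_0(M)=\|P_{>M}u\|_{L^2L^2(d\le R_0)}.
$$
Put $u'=P_{\le M/8}u$ and $G=F(u)-F(u')$. The Fourier transform of $F(u')$ is supported in $|p|\le3M/4$, so $P_{>M}F(u)=P_{>M}G$. We have $|G|\lesssim(|u|^2+|u'|^2)|P_{>M/8}u|$ and $\|u-u'\|_3\lesssim M^{-1/2}$. By H\"older's inequality and \eqref{basic},
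\begin{align}
\label{A_1}
\|G\|_{L^2(L^1\cap L^2)}&\lesssim A(M/8),\\
\label{A_2}
A(M)\lesssim M^{-1}+\|G\|_{L^2L^{6/5}}&\lesssim M^{-1}+(e^{-cR_0}+\delta+M^{-1/2})^2A(M/8)+A_0(M/8),
\end{align}
with constants independent of $R_0$ and $\delta$.

To estimate $A_0(M)$, write Duhamel's formula from the right endpoint of $I$, and let $L=M^{1/3}$. The free term contributes $O(R_0M^{-1})$. The sources with $s-t>L$ contribute $O(R_0^{3/2}L^{-1/2})\|G\|_{L^2L^1}$, by the dispersive estimate and Young's inequality. For $s-L\le t\le s$, the set $\{d\le R_0\}$ stays in $n$ fixed balls of radius $R_0+CL$. By the Cauchy--Schwarz inequality in $s$ and \eqref{smoothing}, these sources contribute at most $CL^{1/2}((R_0+L)/M)^{1/2}\|G\|_{L^2L^2}$. Using \eqref{A_1}, we get
$$
A_0(M)\le C(R_0)\big(M^{-1}+M^{-1/6}A(M/8)\big).
$$

Insert this in \eqref{A_2}, and note that $A(M/8)\lesssim A(M/64)$. Let $\ell=1+2/\kappa$. Choosing $R_0$ large, then $\delta$ small and $M_0$ large, we obtain
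$$
A(M)\le CM^{-1}+64^{-\ell}A(M/64),\quad M\ge M_0.
$$
Since $A(M)\lesssim|I|^{1/2}\le\tau^{3/2}$, iteration yields $A(M)\lesssim M^{-1}+\tau^{3/2}M^{-\ell}$. This is $O(M^{-1})$ for $M\gtrsim\tau^\kappa$. By \eqref{A_1}, $\|P_{>M}F(u)\|_{L^2L^{6/5}}\lesssim M^{-1}$ in the same range.

Finally, $P_{>M}\chi_jP_{\le M/4}$ has norm $O((M\tau^{4/5})^{-\ell'})$ on $L^{6/5}$ for every $\ell'$. So the bound passes from $F(u)$ to $F_j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_fast}]
Let $w=\psi_ju$. As in \eqref{localized},
$$
(\partial_t+iH_0)w=iF(w)+G,\quad\|G\|_{L^1L^2+L^2L^{6/5}}\lesssim1.
$$
Put $A(\lambda,R)=\|\Pi_\lambda w\|_{L^2L^6(d_j>R)}$. We claim that, for fixed $\lambda\ge100\delta$ and $R\sim\tau^\kappa$,
\begin{align}
\label{A_3}
A(\lambda,R)\lesssim1+R^{-1/3}A(\lambda/8,R/16).
\end{align}
Since $A(\lambda,R)\lesssim\tau^{1/2}$ trivially, $\lceil2/\kappa\rceil$ iterations of \eqref{A_3} prove the lemma, provided that $100\delta\le c_08^{-\lceil2/\kappa\rceil}$.

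Let $\chi=\varphi(16(x-x_j(t))/R)$, which is supported in $d_j\le R/8$. Decompose $\Pi_\lambda$ into finitely many multipliers $\Pi_{\lambda,e}=\gamma_e(D-v_j)\Pi_\lambda$. Here $\gamma_e$ is smooth away from $0$, homogeneous of degree $0$, and supported within angle $\pi/12$ of a unit vector $e$. By Mikhlin's theorem, $\gamma_e(D-v_j)$ is bounded on $L^{6/5}$.

Let $z=x-x_j(t)$ with $|z|>R$, and suppose first that $z\cdot e\ge0$. We represent $\Pi_{\lambda,e}w(t,x)$ by Duhamel's formula from the right endpoint of $I$. Let $\sigma=s-t>0$ and $\overline v=(x_j(s)-x_j(t))/\sigma$. For $p$ in the support of the symbol, $p-\overline v$ lies within angle $\pi/6$ of $e$, hence within angle $2\pi/3$ of $z$. Thus, for $y\in\supp\chi(s)$,
$$
|x-y+\sigma p|\ge|z+\sigma(p-\overline v)|-\frac R8\gtrsim|z|+\sigma\<p\>.
$$
By Lemma \ref{lemma_kernel} (3) with $\rho=\<p\>$, the source $\chi F(w)$ contributes $O(|z|^{-\ell})$ for every $\ell$. If $z\cdot e<0$, the same holds for Duhamel's formula from the left endpoint of $I$. Applying the Strichartz estimate to the other terms of both formulas, we obtain
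$$
A(\lambda,R)\lesssim1+\|\Pi_\lambda[(1-\chi)F(w)]\|_{L^2L^{6/5}}.
$$

Now let $w'=(1-\Pi_{\lambda/8})w$. The Fourier transform of $F(w')$ is supported in $|p-v_j|\le3\lambda/4$, and $\chi$ varies on the scale $R$. Therefore $\|\Pi_\lambda[(1-\chi)F(w')]\|_{6/5}=O(R^{-\ell})$ for every $\ell$. The bound for $\|u\|_3^2$ in \eqref{exterior} holds for both $w$ and $w'$ on $\{d_j>R/16\}$, because $w'$ is the convolution of $w$ with a fixed Schwartz function. Hence
$$
\|(1-\chi)(F(w)-F(w'))\|_{6/5}\lesssim(B^{4/3}+R^{-1/3})\|\Pi_{\lambda/8}w\|_{L^6(d_j>R/16)}.
$$
Since $\|\Pi_{\lambda/8}w\|_6\lesssim1$ and $\|B^{4/3}\|_{L^2}\lesssim1$, this gives \eqref{A_3}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Beceanu} M. Beceanu, \textit{A critical center-stable manifold for Schr\"odinger's equation in three dimensions}, Comm. Pure Appl. Math. \textbf{65} (2012), 431--507.
\bibitem{Cazenave} T. Cazenave, \textit{Semilinear Schr\"odinger Equations}, Courant Lecture Notes in Mathematics \textbf{10}, Amer. Math. Soc., 2003.
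\bibitem{Cote} R. C\^ote, \textit{Construction of solutions to the subcritical gKdV equations with a given asymptotical behavior}, J. Funct. Anal. \textbf{241} (2006), 143--211.
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \textit{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. \textbf{27} (2011), 273--302.
\bibitem{DR} T. Duyckaerts, S. Roudenko, \textit{Threshold solutions for the focusing 3D cubic Schr\"odinger equation}, Rev. Mat. Iberoam. \textbf{26} (2010), 1--56.
\bibitem{Enss} V. Enss, \textit{Asymptotic completeness for quantum mechanical potential scattering. I}, Comm. Math. Phys. \textbf{61} (1978), 285--291.
\bibitem{FTY} J. Fr\"ohlich, T.-P. Tsai, H.-T. Yau, \textit{On the point-particle (Newtonian) limit of the non-linear Hartree equation}, Comm. Math. Phys. \textbf{225} (2002), 223--274.
\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, \textit{Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves}, Int. Math. Res. Not. (2004), no. 66, 3559--3584.
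\bibitem{HJW} A. Hassell, Q. Jia, X. Wu, \textit{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.
\bibitem{KM} M. Kawamoto, H. Mizutani, \textit{Modified scattering for the cubic nonlinear Schr\"odinger equation with long-range potentials in one space dimension}, arXiv preprint, December 2024.
\bibitem{KM2} M. Kawamoto, H. Mizutani, \textit{Modified wave operators for the defocusing cubic nonlinear Schr\"odinger equation in one space dimension with large scattering data}, arXiv:2506.01871.
\bibitem{KT} M. Keel, T. Tao, \textit{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.
\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, \textit{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. \textbf{40} (1991), 33--69.
\bibitem{MM} Y. Martel, F. Merle, \textit{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006), 849--864.
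\bibitem{Merle} F. Merle, \textit{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.
\bibitem{Nakanishi} K. Nakanishi, \textit{Asymptotically-free solutions for the short-range nonlinear Schr\"odinger equation}, SIAM J. Math. Anal. \textbf{32} (2001), 1265--1271.
\bibitem{Perelman} G. Perelman, \textit{Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations}, Comm. Partial Differential Equations \textbf{29} (2004), 1051--1095.
\bibitem{RSS} I. Rodnianski, W. Schlag, A. Soffer, \textit{Asymptotic stability of $N$-soliton states of NLS}, arXiv:math/0309114.
\bibitem{Schlag} W. Schlag, \textit{Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation}, Ann. of Math. \textbf{169} (2009), 139--227.
\bibitem{ShenWu} J. Shen, Y. Wu, \textit{Modified wave operators for the critical long-range nonlinear Schr\"odinger equation}, arXiv:2611.31754.
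\bibitem{Tao} T. Tao, \textit{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. \textbf{4} (2007), 1--53.
\bibitem{Yajima} K. Yajima, \textit{A multi-channel scattering theory for some time dependent Hamiltonians, charge transfer problem}, Comm. Math. Phys. \textbf{75} (1980), 153--178.
\end{thebibliography}

\end{document}
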